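\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\swapnumbers
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{numbered}[lemma]{\unskip}
\newenvironment{para}[1]{\begin{numbered}\textbf{#1}\ }{\end{numbered}}
\newcommand{\head}[1]{\par\medskip\noindent\textbf{#1}\ }

\newcommand{\Path}{\operatorname{Path}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ncell}{N^{\mathrm{cell}}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bR}{\mathbf{R}}

\title{Weak units suffice up to dimension four,\\ and no further}
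\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every monoidal category is equivalent to a fair one, in which the tensor
product is strict and the unit is replaced by a contractible category of
units. We determine how far this extends. If $n\le4$, every weak
$n$-category, and in particular every weak monoidal $(n-1)$-category, is
equivalent to a fair one. If $n\ge5$ this is false, already for groupoids:
strict associativity and interchange force all Whitehead products
$\pi_p\times\pi_q\to\pi_{p+q-1}$ with $p,q\ge3$ to vanish, however weak the
units are. Thus Simpson's weak-unit conjecture, in Kock's formulation, fails
for the $5$-type of $S^3\vee S^3$, and there is no such counterexample in
lower dimension.
\end{abstract}

\noindent\emph{Subject classification (MSC2020)}: 18N20, 18M05, 55P15, 55Q15

\section*{Introduction}

\head{Fair monoidal categories.}
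In \cite{Kock-units}, Kock develops Saavedra's description of a unit as a
cancellable object $I$ with an isomorphism $II\to I$. He proves that it
agrees with the classical description (Proposition~2.9). He then shows
(Proposition~5.5) that monoidal categories with strict tensor product are
equivalent to \emph{fair} monoidal categories, which carry a whole
contractible category of units. Together with Mac Lane's strictification
theorem, this says that all the weakness of a monoidal category can be
placed in its units.

\head{Higher dimensions.}
Two questions arise on going up in dimension. The first is whether having
units remains a property and not a structure. It does: see \cite{JK-coh}
for monoidal $2$-categories, and \cite[\S5.4.3]{Lurie} and \cite{Harpaz}
for $\infty$-categories.

The second is whether all compositions can still be made strict, at the
price of weak units. Simpson \cite{Simpson} conjectured that they can, and
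Kock \cite{Kock-fair} made this precise by defining fair $n$-categories.
The conjecture is known for $n\le2$ \cite{Kock-fair}, and Joyal and Kock
\cite{JK-tracks} proved a version for simply connected $3$-types. Henry
\cite{Henry} proved a variant for $\infty$-groupoids in which only `round'
diagrams are composed, and Chanavat and Hadzihasanovic \cite{CH} proved such
a variant for $(\infty,n)$-categories. In these variants the horizontal
composition of $2$-cells is not among the strict operations. The conjecture
with all compositions strict is recorded as open in \cite{Henry} and
\cite{dJKPP}. It is the subject of this paper.

\head{Terminology.}
An \emph{$n$-semicategory} is a strict $n$-category without identities.
Weak $n$-categories are taken in the sense of iterated Segal spaces. A weak
monoidal $(n-1)$-category is a weak $n$-category with a connected space of
objects, and a fair monoidal $(n-1)$-category is a fair $n$-category with
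one object. A semicategory is a \emph{model} of a weak $n$-category, or of a
space, if it maps to it fully faithfully and essentially surjectively. The
definitions are in Section~\ref{Sec:models}.

\head{Overview of results.}
The comparison theorem of \cite{Kock-units} concerns the case $n=2$ of
statement (ii) below.

\begin{thmA}
For an integer $n\ge2$, each of the following statements holds if and only
if $n\le4$.
\begin{enumerate}
\item[(i)] Every weak $n$-category is equivalent to a fair $n$-category.
\item[(ii)] Every weak monoidal $(n-1)$-category is equivalent to a fair
monoidal $(n-1)$-category.
\item[(iii)] Every homotopy $n$-type is the realisation of a fair
$n$-groupoid.
\end{enumerate}
\end{thmA}

The failure for $n\ge5$ does not depend on how weak units are formalised,
because the obstruction does not mention them.

\begin{thmB}
If a space $X$ is modelled by an $n$-semicategory, $n\le\omega$, then
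$[u,v]=0$ for all $u\in\pi_pX$ and $v\in\pi_qX$ with $p,q\ge3$.
\end{thmB}

In Section~\ref{Sec:sliding} we prove a vanishing result (\ref{sliding}) for
strict pairings. It is a form of the Eckmann--Hilton argument in which a
frame of arbitrary cells takes the place of identities. In
Section~\ref{Sec:Whitehead} we build such a pairing from horizontal
composition and identify its obstruction with the Whitehead product. This
gives Theorem~B, and also refutes Henry's `general' form of the conjecture
(\ref{general}).

The last two sections contain the positive part. In
Section~\ref{Sec:pasting} we prove a pasting theorem (\ref{pasting}) for
$3$-dimensional polygraphs, using cube complexes of non-positive curvature.
In Section~\ref{Sec:fair} we use it to construct fair models (\ref{positive}).

\head{Scope and outlook.}
Realisation means the geometric realisation of the nerve. Theorem~B covers
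any other realisation under which the cells of a semicategory become the
iterated paths of the space and compositions become concatenations,
coherently. We make no claim about functors that merely reproduce the
homotopy groups. For $n\le4$ we compare objects. Whether the homotopy
categories of fair and weak $n$-categories are equivalent for $n=3,4$ is not
addressed here.

\section{Semicategories as models}\label{Sec:models}

\begin{para}{Semicategories.}
A $0$-semicategory is a set. An $n$-semicategory $K$ consists of a set $K_0$
of objects, $(n-1)$-semicategories $K(x,y)$, and associative composition
functors $K(x,y)\times K(y,z)\to K(x,z)$. So cells of equal dimension can be
composed in every direction, with strict associativity and interchange. No
identities or whiskerings are assumed. We also allow $n=\omega$. We compose
from left to right, and abbreviate $K(x,y)(f,g)$ to $K(f,g)$.

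Put $N_0K=K_0$ and
\[
N_pK=\coprod_{x_0,\dots,x_p}K(x_0,x_1)\times\dots\times K(x_{p-1},x_p).
\]
Iterating this gives the \emph{nerve} $NK$, an $n$-fold semi-simplicial set
whose elements are grids of cells.
\end{para}

\begin{para}{Fair $n$-categories.}
We unwind the definition of \cite{Kock-fair}. A fair $0$-category is a set
$K$, with $\pi_0K=K$, and the equivalences are the bijections. A \emph{fair
$n$-category} $K$ consists of a set of objects, fair $(n-1)$-categories
$K(x,y)$ and $U(x)$, strictly associative compositions
\[
K(x,y)\times K(y,z)\to K(x,z),\qquad U(x)\times U(x)\to U(x),
\]
and multiplicative functors $U(x)\to K(x,x)$. The functors
\[
U(x)\to *,\qquad U(x)\times K(x,y)\to K(x,y),\qquad
K(x,y)\times U(y)\to K(x,y)
\]
are required to be equivalences. Functors preserve all this structure
strictly. The sets $\pi_0K(x,y)$ are the hom sets of a category $\tau K$,
and $\pi_0K$ is its set of isomorphism classes. A functor is an equivalence
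if it is surjective on $\pi_0$ and an equivalence on all homs. We call $K$ a
\emph{fair $n$-groupoid} if $\tau K$ is a groupoid and all $K(x,y)$ are fair
$(n-1)$-groupoids.

Forgetting the $U(x)$ at every level leaves an $n$-semicategory. A strict
$n$-category is fair, with $U(x)=*$.
\end{para}

\begin{para}{Models.}
A \emph{weak $n$-category} is a complete $n$-fold Segal space $Z$ in which
the space of $n$-cells between any two parallel $(n-1)$-cells is homotopy
discrete. Its homs $Z(x,y)$ are weak $(n-1)$-categories. A homotopy $n$-type
is a constant weak $n$-category, whose homs are its path spaces.

A \emph{comparison} is a map $e:NK\to Z$ of $n$-fold semi-simplicial spaces.
It induces comparisons on homs. For $n=0$ we say that $K$ is a \emph{model}
of $Z$ if $K\to\pi_0Z$ is bijective. For $n>0$ we require that
$K_0\to\pi_0Z_0$ is surjective and that each $K(x,y)$ is a model of
$Z(ex,ey)$. A fair $n$-category is \emph{equivalent} to $Z$ if it is a model
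of $Z$ by a comparison that sends weak units to identities.
\end{para}

\begin{para}{Realisation.}
For a set $K$ put $BK=K$. In general let $BK$ be the realisation of the
semi-simplicial space $p\mapsto B(N_pK)$; for $n=\omega$ take the union over
the skeleta of $K$. This is a homotopy colimit of $NK$, so a comparison with
a space $X$ amounts to a map $e:BK\to X$. The structure maps
\[
\Delta^p\times B(N_pK)\longrightarrow BK
\]
give, for $p=1$, the comparisons $BK(x,y)\to\Path_{ex,ey}X$. For $n=\omega$
and any space $X$, being a model means that $K$ and all its iterated homs
meet every component of the corresponding iterated path spaces. We call $K$
\emph{groupoidal} if it is a model of some space.

We use three standard facts on semi-simplicial spaces \cite[\S2]{ERW}. A map
that is $(k-p)$-connected in each degree $p$ has $k$-connected realisation.
If $F\neq\emptyset$, then $\|F^{\bullet+1}\|$ is weakly contractible. If all
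the squares formed by a map $E\to E'$ and the face operators are homotopy
cartesian, then $E_0$ is the homotopy pullback of $\|E\|\to\|E'\|\leftarrow
E'_0$ (Segal's theorem).
\end{para}

\begin{lemma}\label{basic}
If $K$ is a model of a space $X$, then $e:BK\to X$ is a weak equivalence.
Homs and finite products of groupoidal semicategories are groupoidal, and for
groupoidal $K,L$ the maps
\[
BK(x,y)\to\Path_{x,y}BK,\qquad B(K\times L)\to BK\times BL
\]
are weak equivalences.
\end{lemma}

\begin{proof}
It is immediate from the definition that a product of models is a model of
the product. So it is enough to prove the first assertion.

Let $\check C_p$ be the space of tuples $(x_0,\dots,x_p,\sigma)$, where
$x_l\in K_0$ and $\sigma:\Delta^p\to X$ has vertices $ex_l$. Then $e$ factors
as $BK\to\|\check C\|\to X$. The second map is a weak equivalence: its
homotopy fibres are of the form $\|F^{\bullet+1}\|$, with $F\neq\emptyset$
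because $K_0\to\pi_0X$ is surjective. Restriction to the spine identifies
$\check C_p$, up to homotopy, with a disjoint union of products of path
spaces. Hence $B(N_pK)\to\check C_p$ is a disjoint union of comparisons of
models for $p\ge1$, and it is a bijection for $p=0$.

For finite $n$ we conclude by induction on $n$. For $n=\omega$, the same
argument shows that if all comparisons of models are $k$-connected then they
are all $(k+1)$-connected, and they are $0$-connected by definition.
\end{proof}

\begin{lemma}\label{fairgpd}
A fair $n$-groupoid $K$ is a model of $BK$.
\end{lemma}

\begin{proof}
We use induction on $n$, proving also that $\pi_0K=\pi_0BK$ and that
equivalences induce weak equivalences. The case $n=0$ is trivial. By
induction and \ref{basic}, $B$ preserves products of homs of $K$ up to weak
equivalence. The unit axioms then say that composition with a weak unit is a
weak equivalence between the realisations of homs. Since $\tau K$ is a
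groupoid, the same holds for composition with any $1$-cell.

Fix an object $y$ and put
\[
E_p=\coprod_{x_0,\dots,x_p}
B\big(K(x_0,x_1)\times\dots\times K(x_{p-1},x_p)\times K(x_p,y)\big).
\]
By the previous paragraph, the map $E_\bullet\to B(N_\bullet K)$ that forgets
the last factor satisfies the hypothesis of Segal's theorem. So the homotopy
fibre of $\|E\|\to BK$ over $x$ is $BK(x,y)$. For the same reason the vertex
maps $E_p\to E_0^{p+1}$ are weak equivalences, so $\|E\|$ is weakly
contractible. A point of $E_p$ is a $(p+1)$-simplex with last vertex $y$, and
this lifts $\|E\|\to BK$ to the space of paths ending at $y$. Comparing
homotopy fibres, we find that $BK(x,y)\to\Path_{x,y}BK$ is a weak
equivalence. Thus $K$ is a model of $BK$, and $\pi_0BK=\pi_0K$. Finally, an
equivalence induces a surjection on components and weak equivalences on path
spaces, hence a weak equivalence.
\end{proof}

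\section{Partial pairings}\label{Sec:sliding}

In this section all semicategories are groupoidal and of dimension at least
$2$. We write $J=[0,1]$. A map of pairs means a commutative square, so the
second member of a pair need not be a subspace of the first.

\begin{para}{The obstruction.}
A \emph{partial pairing} consists of functors $A_0\to A$ and $C_0\to C$, and
two functors
\[
F:A\times C_0\to M,\qquad G:A_0\times C\to M
\]
that agree on $A_0\times C_0$. Given maps of pairs
\[
u:(D^i,\partial D^i)\to(BA,BA_0),\qquad v:(D^j,\partial D^j)\to(BC,BC_0),
\]
consider the span
$D^i\times\partial D^j\leftarrow\partial D^i\times\partial D^j\to
\partial D^i\times D^j$. It is a cofibrant diagram. By \ref{basic}, the map
$u\times v$ on it therefore lifts, uniquely up to homotopy, to the span
\[
B(A\times C_0)\leftarrow B(A_0\times C_0)\to B(A_0\times C).
\]
Applying $F$ and $G$ gives a map
\[
o(u,v):\partial(D^i\times D^j)\longrightarrow BM .
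\]
Its homotopy class depends only on those of $u$ and $v$.
\end{para}

\begin{prop}\label{sliding}
If $i,j\ge2$, then $o(u,v)$ is null-homotopic.
\end{prop}

The proof takes two lemmas. The first surrounds $u$ and $v$ by extra cells,
and the second uses the room so obtained.

\begin{para}{Frames.}
A \emph{frame} consists of objects $x_0,\dots,x_3$ and $1$-cells
$f_{ab}:x_{a-1}\to x_a$ of $A_0$, for $1\le a\le3$ and $0\le b\le3$. Put
\[
\bA_0=\prod_{1\le a,b\le3}A_0(f_{a,b-1},f_{ab}),
\]
and let $\bA$ be the same product with the central factor, $a=b=2$, taken in
$A$. An element of $\bA$ is a $3\times3$ grid.

A pair of edges of $\Delta^3$ determines a rectangle in this grid. Let
$\Lambda\subset\Delta^3$ be the union of the edges $01$ and $23$. The
rectangle avoids the centre precisely when one of the two edges lies in
$\Lambda$, and then its composite is defined in $A_0$. So the structure maps
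of the realisation, used twice, give a map of pairs
\begin{equation}\label{framemap}
(\Delta^3,\Lambda)\times(\Delta^3,\Lambda)\times(B\bA,B\bA_0)
\longrightarrow(BA,BA_0).
\end{equation}
We identify $J$ with the edge $12$ of $\Delta^3$. Put $D=D^{i-2}$ and
$D^i=J\times J\times D$.
\end{para}

\begin{lemma}\label{frame}
There are a frame and a map $c:(D,\partial D)\to(B\bA,B\bA_0)$ such that $u$
is homotopic to the restriction of \eqref{framemap} along
$J\times J\times D\to\Delta^3\times\Delta^3\times B\bA$.
\end{lemma}

\begin{proof}
The subspace $\partial(J\times J)\times D$ of $\partial D^i$ deformation
retracts onto a circle. In $BA_0$ every point is connected to an object, and
every path between objects is homotopic to a $1$-cell. So after a homotopy we
may suppose that on this subspace $u$ is the boundary formed by two parallel
$1$-cells $f,f':x\to x'$ of $A_0$. Then $u$ is adjoint to a map from
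$(D,\partial D)$ to a pair of double path spaces. By \ref{basic} this map
lifts, up to homotopy, to $(BA(f,f'),BA_0(f,f'))$.

Choose $1$-cells $g:x\to x$ and $g':x'\to x'$ in $A_0$, and take the frame
with columns $(g,g,g,g)$, $(f,f,f',f')$ and $(g',g',g',g')$. The eight outer
factors of $\bA$ are non-empty. Choose a point in each, and use \ref{basic}
once more to lift from the product of the realisations to $B\bA$.
\end{proof}

Choose likewise a frame for $v$, with products $\bC_0\to\bC$, and a map $c'$
defined on $D'=D^{j-2}$.

\begin{para}{A square.}
Let $Q\subset\Delta^3\times\Delta^3$ be the union of the two triangles
\[
(00,\,21,\,33)\qquad\text{and}\qquad(00,\,12,\,33).
\]
It is a square with diagonal $d=(00,33)$. Both projections $Q\to\Delta^3$ are
injective on each simplex, and \emph{each of the four sides is sent into
$\Lambda$ by one of the projections}.

Let $\sigma,\tau$ be simplices of $Q$, of dimensions $p,q$. Using the first
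projection for $\bA$ and the second for $\bC$, we get a functor
$\bA\times\bC\to N_qN_p(A\times C)$. If $\sigma$ and $\tau$ are edges, not
both equal to $d$, then one of the two rectangles avoids its centre. So the
composite lies in $A\times C_0$ or in $A_0\times C$, and $F$ or $G$ takes it
to $M$. When both apply they agree.
\end{para}

\begin{lemma}\label{square}
These functors extend to a family $\bA\times\bC\to N_qN_pM$, indexed by all
pairs $(\sigma,\tau)$ and compatible with the face operators. Hence there is
a map $H:Q\times Q\times B(\bA\times\bC)\to BM$.
\end{lemma}

\begin{proof}
All objects and $1$-cells of the grids lie in $A_0\times C_0$, where $F=G$.
If $(\sigma,\tau)\neq(d,d)$, every entry of the grid indexed by
$(\sigma,\tau)$ comes from a pair of edges that includes a side. So the
functor is already defined on each entry, and the entries are composable.
Compatibility with outer faces is clear.

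An inner face operator composes two entries $(\sigma_1,\tau)$ and
$(\sigma_2,\tau)$ to give $(d,\tau)$, or does the same in the other
direction. If $\tau$ is a side, one and the same functor, $F$ or $G$,
computes all three, so compatibility holds.

It remains to define the functor for $(d,d)$. This cell is a face of the four
cells $(T,d)$ and $(d,T')$, where $T$ and $T'$ range over the two triangles,
and each of them proposes a value. The values proposed by $(T,d)$ and
$(d,T')$ agree: by the interchange law in $M$, both are the total composite
of the $2\times2$ grid $(T,T')$. Since this holds for all $T$ and $T'$, the
four values coincide.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sliding}]
Let $h:\Delta^3\to J$ be the affine map sending the vertices $0,1,2,3$ to
$0,0,1,1$. Then $h^{-1}(\partial J)=\Lambda$, and $h\times h$ is a
homeomorphism from $Q$ to $J\times J$. Collecting the first and the second
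coordinates separately, we obtain
\[
Q\times Q\times D\times D'\cong(J\times J\times D)\times(J\times J\times D')
=D^i\times D^j .
\]
By \ref{basic} we can lift $c\times c'$, up to homotopy, to a map
$D\times D'\to B(\bA\times\bC)$, together with compatible lifts of its
restrictions to $D\times\partial D'$, $\partial D\times D'$ and
$\partial D\times\partial D'$. Composing with $H$ gives a map
$D^i\times D^j\to BM$. We claim that its boundary is $o(u,v)$.

Over $D^i\times\partial D^j$ every entry lies in $A\times C_0$, because either
the second rectangle avoids the centre or the second grid lies in $\bC_0$. So
there the map is $BF$ composed with a map to $B(A\times C_0)$. The same holds
for $G$ over $\partial D^i\times D^j$, compatibly on the intersection. Each
projection $Q\to\Delta^3$ is linearly homotopic to its composite with
$\Delta^3\to J\subset\Delta^3$, and under this homotopy points of $\Lambda$
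stay in $\Lambda$. By \ref{frame}, our maps therefore project to $u\times v$
up to a homotopy of spans. This proves the claim.
\end{proof}

\begin{para}{Historical remarks.}
That cells can be slid past each other without units was observed by Kock
\cite{Kock-comm} for double semigroups. The pairing of the next section uses
the crossing configuration of Forest \cite{Forest}, who showed that two
$3$-cells acting on the two diagonals of a $2\times2$ grid need not commute.
Proposition~\ref{sliding} shows what strictness does to this configuration
one dimension higher.
\end{para}

\section{Whitehead products}\label{Sec:Whitehead}

We now prove Theorem~B. Let $K$ be a model of $X$, and put $i=p-1\ge2$ and
$j=q-1\ge2$. If $n\le4$, then $\pi_{p+q-1}X=0$, so we assume $n\ge5$. We may
take the base point to be the image of an object $x$.

\begin{para}{The crossing pairing.}
Choose a $1$-cell $I:x\to x$ in the component of the constant loop, and put
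$M=K(I,I)$ and $M'=K(II,II)$. These are semigroups under vertical
composition, which we write as juxtaposition. Horizontal composition is a
homomorphism $*:M\times M\to M'$. Define a partial pairing with values in
$M'$ by
\[
A_0=M^4\times M\times M\xrightarrow{\ 1\times*\ }A=M^4\times M',\qquad
C_0=M\times M\xrightarrow{\ *\ }C=M',
\]
\begin{align*}
F(a,b,a',b',w;\gamma,\beta)&=(a*b\beta)\;w\;(\gamma a'*b'),\\
G(a,b,a',b',\alpha,\delta;w')&=(a\alpha*b)\;w'\;(a'*\delta b').
\end{align*}
On $A_0\times C_0$ we have $w=\alpha*\delta$ and $w'=\gamma*\beta$, and both
functors give $a\alpha\gamma a'*b\beta\delta b'$.
\end{para}

\begin{para}{Passage to topological semigroups.}\label{rigid}
The triple $(M,M',*)$ is an algebra for a two-sorted algebraic theory. By
\ref{basic}, applying $B$ gives a functor from this theory to spaces that
preserves products up to weak equivalence. Every such functor is weakly
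equivalent to one that preserves products strictly \cite{Bergner}. So we
obtain topological semigroups $\bM,\bM'$ and a homomorphism
$*:\bM\times\bM\to\bM'$. The obstruction $o$ is defined by maps of the
theory, so it is unaffected by this replacement.

Put $S=\partial D^i$ and $S'=\partial D^j$. Take a point $a\in\bM$, maps
$\alpha,\delta:S\to\bM$ and $\gamma,\beta:S'\to\bM$, and extensions
$w:D^i\to\bM'$ of $\alpha*\delta$ and $w':D^j\to\bM'$ of $\gamma*\beta$.
Proposition~\ref{sliding} says that the map
$o:\partial(D^i\times D^j)\to\bM'$,
\begin{equation}\label{o}
o(s,t)=\begin{cases}
\big(a*a\beta(t)\big)\;w(s)\;\big(\gamma(t)a*a\big)&\text{on }D^i\times S',\\
\big(a\alpha(s)*a\big)\;w'(t)\;\big(a*\delta(s)a\big)&\text{on }S\times D^j,
\end{cases}
\end{equation}
is null-homotopic.

Let $Y$ and $Y'$ be the realisations of the nerves of $\bM$ and $\bM'$. Apply
the proof of \ref{basic} to $K(x,x)$, keeping only the object $I$, or only
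$II$. It shows that $Y$ and $Y'$ are weakly equivalent to the identity
component of $\Omega X$, and that $\bM\to\Omega Y$ and $\bM'\to\Omega Y'$ are
weak equivalences. Likewise $\|\bM\times\bM\|\to Y\times Y$ is a weak
equivalence. So $*$ defines a homotopy class $\mu:Y\times Y\to Y'$. Since $*$
is a restriction of the composition of $K(x,x)$, the class $\mu$ is
concatenation of loops.
\end{para}

\begin{para}{A test space.}
Let $\bL$ be the topological semicategory freely generated by a chain
$0\to1\to2\to3\to4$ with spaces of generating arrows $(*,S,S',*)$. Let $\bR$
be the one with spaces $(*,S',S,*)$. The realisations $L$ and $R$ of their
nerves are homotopy equivalent to their spines. Writing $\Sigma$ for
unreduced suspension, we have
\[
L\simeq\Sigma S\vee\Sigma S',\qquad R\simeq\Sigma S'\vee\Sigma S .
\]
We call these four spheres $\alpha,\gamma$ and $\beta,\delta$, in this order.

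The lists of maps $(a,\alpha,\gamma,a)$ and $(a,\beta,\delta,a)$ define
functors to $\bM$, and hence maps $\lambda:L\to Y$ and $\rho:R\to Y$. Every
pair of homotopy classes arises in this way, because $\bM\simeq\Omega Y$ and
$Y$ is a simple space. Composing the functors with $*$ gives a map
\begin{equation}\label{canonical}
\|\bL\times\bR\|\longrightarrow Y',
\end{equation}
which is homotopic to the projection to $L\times R$ followed by
$\mu(\lambda\times\rho)$.

In $\bL\times\bR$, the space of arrows $12\to23$ is $S\times S$, and the space
of arrows $21\to32$ is $S'\times S'$. Attach cells $\Sigma D^i$ and
$\Sigma D^j$ to $\|\bL\times\bR\|$ along the suspensions of the two diagonals,
and call the result $E'$. Attaching the same cells to $L\times R$ gives a
space $E$, with a map $E'\to E$. The attaching maps in $L\times R$ have
classes $\alpha+\delta$ and $\gamma+\beta$.

Let $T\subset\Delta^4\times\Delta^4$ be the union of the tetrahedra
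\[
(00,\,12,\,23,\,44)\qquad\text{and}\qquad(00,\,21,\,32,\,44).
\]
There is an evident map $T\times S\times S'\to\|\bL\times\bR\|$. On the spine
of the first tetrahedron, the parameter $s\in S$ occurs only in the middle
edge. So on that spine the map extends to parameters in $D^i\times S'$, with
values in $E'$. Similarly, on the second spine it extends to $S\times D^j$.
Choose a homotopy, relative to the end points, that moves the first spine
across its tetrahedron to the edge $(00,44)$, and then across the other
tetrahedron to the second spine. We get a family of paths in $E'$ from $00$ to
$44$, parametrised by the sphere
\[
(D^i\times S')\ \cup\ (J\times S\times S')\ \cup\ (S\times D^j).
\]
Let $\theta:S^{i+j}\to E'$ be its adjoint. We use the same letter for the
composite to $E$.
\end{para}

\begin{lemma}\label{null}
If the restriction of $\chi:E\to Y'$ to $L\times R$ is homotopic to
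$\mu(\lambda\times\rho)$, then $\chi\theta$ is null-homotopic.
\end{lemma}

\begin{proof}
By homotopy extension we can deform $E'\to E\to Y'$ so that it equals
\eqref{canonical} on $\|\bL\times\bR\|$. Since $\bM'\to\Omega Y'$ is a weak
equivalence, we can further arrange that on the two cells it is given by
extensions $w$ and $w'$ as in \ref{rigid}. The three factors in each line of
\eqref{o} span a $3$-simplex of $Y'$. These simplices extend the first half of
the chosen homotopy over $D^i\times S'$, and the second half over
$S\times D^j$. Hence $\chi\theta$ is homotopic to the adjoint of $o$, which is
null-homotopic.
\end{proof}

\begin{lemma}\label{degree}
The group $H_{i+j}(E)$ has a basis consisting of $\alpha\times\beta$ and
$\gamma\times\delta$, together with $\alpha\times\delta$ and
$\gamma\times\beta$ if $i=j$. The coefficient of $\alpha\times\beta$ in the
class of $\theta$ is $\pm1$.
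\end{lemma}

\begin{proof}
The attached cells have dimension less than $i+j$, so the first assertion is
the K\"unneth formula. Let $h:\Delta^4\to J$ be the affine map sending the
vertices to $0,0,1,1,1$. It defines maps $L\to\Sigma S$ and $R\to\Sigma S'$
that collapse all but the spheres $\alpha$ and $\beta$. Take the poles at $1$
as base points. The resulting map $L\times R\to\Sigma S\wedge\Sigma S'$ is
constant on both attaching spheres, so it extends by constants to a map
$\kappa:E\to S^{i+j}$. The coefficient in question is the degree of
$\kappa\theta$, up to sign.

Under $h\times h$ the two spines become the two halves of
$\partial(J\times J)$, one through $(0,1)$ and the other through $(1,0)$. So
the homotopy between them covers the open square with degree $\pm1$. The
preimage under $\kappa\theta$ of the open set $(0,1)^2\times S\times S'$ lies
in the middle part of the sphere. There the map is the product of this
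covering of the square with the identity of $S\times S'$. Hence the degree is
$\pm1$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $W=S^p\vee S^q$, with inclusions $\iota_p$ and $\iota_q$. We use two
classical facts \cite{Whitehead}. The ring $H_*(\Omega W)$ is the tensor
algebra on the classes $\xi$ and $\eta$ of the adjoints of $\iota_p$ and
$\iota_q$, and
\[
\pi_{p+q-1}W=\pi_{p+q-1}S^p\oplus\pi_{p+q-1}S^q\oplus
\mathbb Z\,[\iota_p,\iota_q].
\]
Map $L$ and $R$ to $\Omega W$ by sending the spheres
$\alpha,\gamma,\beta,\delta$ to the homotopy classes $\xi,\eta,-\eta,-\xi$.
The product map $L\times R\to\Omega W$ kills both attaching spheres, so it
extends to $\chi_0:E\to\Omega W$. In homology, $\chi_0$ sends
$\alpha\times\beta$ to $-\xi\eta$, and the other basis elements to multiples
of other words. By \ref{degree}, the coefficient of $\xi\eta$ in the class of
$\chi_0\theta$ is $\pm1$. The first two summands of $\pi_{p+q-1}W$ contribute
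only powers of $\xi$ or of $\eta$. Hence the adjoint of $\chi_0\theta$ is
\[
\iota_p\zeta+\iota_q\zeta'\pm[\iota_p,\iota_q]
\]
for some $\zeta\in\pi_{p+q-1}S^p$ and $\zeta'\in\pi_{p+q-1}S^q$.

Now let $u\in\pi_pX$ and $v\in\pi_qX$, and let $f:W\to X$ be the map they
define. Since $\Omega f$ preserves concatenation, Lemma~\ref{null} applies to
$\Omega f\circ\chi_0$. Therefore
\[
u\zeta+v\zeta'\pm[u,v]=0\qquad\text{for all }u,v .
\]
Taking $v=0$ gives $u\zeta=0$, and taking $u=0$ gives $v\zeta'=0$. So
$[u,v]=0$.
\end{proof}

\begin{cor}\label{negative}
For $n\ge5$, the $n$-type of $S^3\vee S^3$ has no model. It is not equivalent
to a fair $n$-category, and it is not the realisation of a fair $n$-groupoid.
\end{cor}

\begin{proof}
The Whitehead product of the two inclusions has infinite order in $\pi_5$.
Apply Theorem~B, and \ref{fairgpd} for the last assertion.
\end{proof}

Henry's general Simpson conjecture \cite{Henry} asserts that his weak model
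category of non-unital strict $\omega$-categories, in which whiskerings are
also defined, presents the homotopy theory of spaces. The globes are to
correspond to contractible spaces. This too is impossible.

\begin{cor}\label{general}
Suppose given a weak model structure on non-unital strict
$\omega$-categories, with or without whiskerings, in which the boundary
inclusions of the globes are cofibrations. Then no equivalence between its
$\infty$-category and that of spaces takes all globes to contractible spaces.
\end{cor}

\begin{proof}
Suppose there is such an equivalence, and let $K$ be a fibrant object
corresponding to $X=S^3\vee S^3$. For a multi-index $p$, let $\Gamma_p$ be
freely generated by a grid of shape $p$, so that $NK_p=\Hom(\Gamma_p,K)$. It
is built from globes by pushouts along cofibrations out of globes, so it is
cofibrant and corresponds to a contractible space. The natural maps
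$\Hom(\Gamma_p,K)\to\Map(\Gamma_p,K)\simeq X$ form a comparison. The iterated
path space of $X$ between two parallel cells of $K$ is then the derived space
of extensions from the boundary of a globe to the globe. Each of its
components contains a strict extension, since the boundary inclusion is a
cofibration and $K$ is fibrant. So $K$ is a model of $X$, contrary to
Theorem~B.
\end{proof}

\section{Pasting up to dimension three}\label{Sec:pasting}

From now on, the nerve of a strict category with identities is regarded as a
multi-simplicial set.

\begin{para}{Segal equivalences.}
A map $Y\to Y'$ of $k$-fold simplicial sets is a \emph{Segal equivalence} if
$\Map(Y',Z)\to\Map(Y,Z)$ is a weak equivalence for every Reedy fibrant
$k$-fold simplicial space $Z$ that satisfies the Segal condition in each
variable. These maps have the two-out-of-three property. The injective ones
are stable under pushout, and maps to such a $Z$ extend along them. Inner
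anodyne maps of simplicial sets are Segal equivalences \cite{JT}. Finally, a
map is a Segal equivalence if it is one in some of the variables, for each
fixed value of the others. This follows by writing the mapping space as a
homotopy end over the other variables.
\end{para}

\begin{para}{Cube complexes.}
A cube complex is \emph{directed} if its edges are oriented so that opposite
sides of each square agree. Triangulating each $r$-cube as $\Delta[1]^r$ then
gives a simplicial set. Its fundamental category $\tau_1$ is generated by the
edges, with one relation for each square.

The \emph{link condition} says that the link of every vertex is a flag
simplicial complex. In that case the universal cover of each component is
CAT(0) \cite[Appendix~B]{Leary}, and it has the following properties
\cite{Sageev,Chepoi}. Each hyperplane separates it into two parts. An edge
path is geodesic if and only if it crosses no hyperplane twice. Any two
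geodesics with the same ends are related by moves across squares. The
vertices on geodesics from $x$ to $y$ form a finite distributive lattice
$[x,y]$, which is Boolean if and only if $x$ and $y$ are opposite corners of a
cube.
\end{para}

\begin{lemma}\label{cubes}
Let $Y$ be the triangulation of a directed cube complex satisfying the link
condition. Then $Y\to N\tau_1Y$ is inner anodyne.
\end{lemma}

\begin{proof}
In a universal cover, all edges dual to a hyperplane cross it in the same
direction. So directed paths are geodesic, and every geodesic between the ends
of a directed path is directed. Hence the fundamental category of the cover is
a poset whose intervals are the lattices $[x,y]$. Paths and square moves lift
to the cover. It follows that the simplices of $N\tau_1Y$ with a given
composite $c$ correspond to the chains from $x$ to $y$ in $[x,y]$, where
$x\to y$ is a lift of $c$. The subset $Y$ consists of those simplices for
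which $[x,y]$ is Boolean.

We attach the other simplices in order of the length of $c$. Let $O$ be the
nerve of the open interval $(x,y)$. The attachment for $c$ is a pushout of
\begin{equation}\label{join}
(\Delta^0\star O)\cup_O(O\star\Delta^0)\ \subset\
\Delta^0\star O\star\Delta^0 .
\end{equation}
Since $[x,y]$ is not Boolean, the join $a$ of its atoms is less than $y$. The
inequalities $z\ge z\wedge a\le a$ in $(x,y)$ show that $O$ is contractible.
So the inclusion of the vertex $a$ in $O$ is anodyne.

Adjoining the triangle $\Delta^0\star a\star\Delta^0$ to the left side of
\eqref{join} is a pushout of $\Lambda^2_1\subset\Delta^2$. What remains is the
pushout-join of $a\to O$ with $\emptyset\to\Delta^0$ on both sides. This
operation preserves pushouts, composites and retracts, and it takes a horn
$\Lambda^m_l\subset\Delta^m$ to the inner horn
$\Lambda^{m+2}_{l+1}\subset\Delta^{m+2}$. So \eqref{join} is inner anodyne.
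\end{proof}

\begin{para}{Solid polygraphs.}
For a polygraph $P$, let $P^*$ be the strict category it generates freely,
and let $P_{\le k}$ be its $k$-skeleton. Suppose that the sources and targets
of all $2$-generators are non-empty paths. Then the $2$-cells of $P^*$ are the
isomorphism classes of labelled \emph{pasting schemes} \cite{Power,JS}. These
are the finite, connected, acyclic directed plane graphs with a single source
and a single sink, both on the outer boundary. Each bounded face lies between
two non-empty directed paths. A pasting scheme has no non-trivial
automorphisms. It is determined by its edges and faces, together with the
source and target lists of each face and of the whole scheme.

We call a $1$-cell \emph{solid} if it is a non-empty path. A $2$-cell between
solid $1$-cells is \emph{solid} if no edge of its pasting scheme lies on both
its source and its target. Solid cells are closed under composition. A
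polygraph of dimension at most $3$ is \emph{solid} if the sources and targets
of its $2$- and $3$-generators are solid.

For $P$ of dimension $k$, let $\Ncell P\subset NP^*$ be obtained from
$NP^*_{\le k-1}$ by attaching the nerve of a $k$-globe for each $k$-generator.
\end{para}

\begin{prop}\label{pasting}
If $P$ is solid of dimension $k$, with $1\le k\le3$, then $\Ncell P\subset NP^*$
is a Segal equivalence.
\end{prop}

For $k=2,3$ we use the following directed cube complexes. For each
$k$-generator $A$, adjoin to $P_{\le k-1}$ a $(k-1)$-generator parallel to the
source of $A$, called a \emph{hole}. Given parallel $(k-2)$-cells $f,g$, the
$r$-cubes of $\square(f,g)$ are the $(k-1)$-cells from $f$ to $g$ in which
holes occur exactly $r$ times. Faces are obtained by replacing a hole with the
source or the target of its generator.

\begin{lemma}\label{link}
The complex $\square(f,g)$ satisfies the link condition.
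\end{lemma}

\begin{proof}
A corner of an $r$-cube at a vertex $v$ is a way of obtaining $v$ by
substituting a source or a target into each of $r$ holes. We call the $r$
substituted pieces of $v$ \emph{blocks}, remembering the generator and the
choice of end. For $k=2$ the blocks are non-empty intervals in a path, and the
corners are exactly the pairwise disjoint families of blocks. This is a flag
complex.

Let $k=3$. The blocks of a corner have non-empty, disjoint sets of faces.
Since a block is solid, its source consists of the edges that are inputs of
its faces but not outputs, in their order as a path; similarly for its target.
So a corner is determined by its blocks, and the link is a simplicial complex.

Suppose now that some blocks span corners pairwise. Being solid, each is a
chain of discs joined end to end at \emph{pinch points}. Erase the interior of
all these discs. This leaves a pasting scheme in which each block is a chain
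of faces. At a vertex $z$ the incoming edges are linearly ordered, and so are
the outgoing edges. A block with a pinch point at $z$ occupies a gap between
two consecutive incoming edges and a gap between two consecutive outgoing
edges. Different blocks occupy different gaps.

Two blocks that span a corner are separated by a directed path from the source
to the sink, as one sees by writing the scheme with two holes as a vertical
composite. So at a common pinch point their incoming gaps are in the same
order as their outgoing gaps. We can therefore cut $z$ along all these pairs
of gaps at once, and each resulting vertex keeps an incoming and an outgoing
edge. Doing this at every vertex merges each chain into a single face. The new
graph is plane, has the same source and sink, and is acyclic because it maps
to the old one. So it is a pasting scheme, and it is a corner with the given
blocks.
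\end{proof}

\begin{proof}[Proof of Proposition \ref{pasting}]
For $k=1$ apply \ref{cubes} to the graph $P$. Let $k\ge2$, and use induction.
Let $P(m)$ be obtained from $P_{\le k-1}$ by adjoining a hole $(A,\theta)$ for
each $k$-generator $A$ and each monotone surjection $\theta:[m]\to[1]$. The
categories $P(m)^*$ form a simplicial object. An operator $\varphi$ sends
$(A,\theta)$ to $(A,\theta\varphi)$, which means the source or the target of
$A$ when $\theta\varphi$ is constant. Let $T$ be the $k$-fold simplicial set
with $T_{\bullet,m}=NP(m)^*$. The inclusion factors as
\[
\Ncell P\longrightarrow T\longrightarrow NP^* .
\]

For fixed $m$, the first map is the inclusion into $NP(m)^*$ of
$NP^*_{\le k-1}$ with a globe attached for each hole. By the induction
hypothesis for $P_{\le k-1}$ and for $P(m)$, and two-out-of-three, it is a
Segal equivalence.

The simplicial set $m\mapsto P(m)^*(f,g)$ is the triangulation of
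$\square(f,g)$. Its fundamental category is $P^*(f,g)$. Indeed, $\tau_1$ is a
left adjoint that preserves products, so applying it to all these homs gives a
$k$-category with the universal property of $P^*$. For fixed values of the
first $k-1$ variables, the second map is therefore a disjoint union of finite
products of the maps in \ref{cubes}, which applies by \ref{link}. So it is
inner anodyne.
\end{proof}

\begin{para}{Historical remarks.}
Dimension two is the setting of the pasting theorem of Hackney, Ozornova,
Riehl and Rovelli \cite{HORR}. The method of attaching a composite along its
contractible poset of factorisations is due to Campion \cite{Campion}.
Chanavat \cite{Chanavat} proves the analogue of \ref{pasting} for regular
$3$-polygraphs, whose generators have no pinch points in their boundaries. We
have to allow pinch points, since a model needs $3$-cells out of horizontal
composites. For directed paths in non-positively curved cube complexes,
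compare \cite{GM}. The idea, used below, of taking a free skeleton and pulling
back the top cells is that of \cite{JK-tracks}.
\end{para}

\section{Fair $4$-categories}\label{Sec:fair}

\begin{thm}\label{positive}
For $n\le4$, every weak $n$-category $Z$ is equivalent to a fair $n$-category
with one object for each component of $Z_0$.
\end{thm}

We treat $n=4$. For smaller $n$, the same construction is stopped at
generators of dimension $n-1$. We take $Z$ to be Reedy fibrant. The space of
$k$-cells of $Z$ with a given boundary is then the space of extensions of a
map from the nerve of the boundary of the $k$-globe to the nerve of the globe.

\begin{para}{The generators.}\label{generators}
We construct a solid $3$-polygraph $P$, subpolygraphs $P^0$ and $P^1$, and a
map $e:NP^*\to Z$. The generators of $P^j$ above dimension $j$ will provide
the weak units of $j$-cells. There will be retractions
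$r_j:P^{j*}\to P^{j*}_{\le j}$ that send these generators to identities, and
we arrange that
\begin{equation}\label{unitcond}
e=e\circ Nr_j\quad\text{on }NP^{j*},\qquad j=0,1 .
\end{equation}

As objects, take one point in each component of $Z_0$. Every generator of
dimension at most $j$ is put into $P^j$. For $k=1,2,3$ in turn, consider each
pair $c,c'$ of parallel solid $(k-1)$-cells, or each pair of objects if $k=1$.
Adjoin the following $k$-generators from $c$ to $c'$.
\begin{enumerate}
\item[(a)] One generator for each extension to the $k$-globe of the map from
its boundary to $Z$ given by $c$ and $c'$.
\item[(b)] One further generator if, for some $j\in\{0,1\}$ with $j<k$, both
$c$ and $c'$ lie in $P^{j*}$ and $r_jc=r_jc'$. It is put into $P^j$ for each
such $j$.
\end{enumerate}
Write $P^{01}=P^0\cap P^1$.

We must extend $e$ to dimension $k$; to ease notation, let $P$ stand for
$P_{\le k}$. The map is prescribed on $NP^*_{\le k-1}$, on the globes of type
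(a), and, by \eqref{unitcond}, on $NP^{j*}$ for $j<k$. A cell of $P^*$ comes
from a subpolygraph exactly when all the generators occurring in it do, and
then it comes from a unique cell. This is clear from the descriptions by
paths, pasting schemes and square moves. In particular
$NP^{0*}\cap NP^{1*}=NP^{01*}$. The prescriptions agree there because
$r_0r_1=r_0$, and on the other overlaps by induction. For $k\ge2$, consider
\[
\Ncell P\ \subset\ \Ncell P\cup NP^{01*}\ \subset\ \Ncell P\cup NP^{0*}\
\subset\ \Ncell P\cup NP^{0*}\cup NP^{1*}.
\]
These inclusions are pushouts of
\[
\Ncell P^{01}\subset NP^{01*}\qquad\text{and}\qquad
\Ncell P^j\cup NP^{01*}\subset NP^{j*}\quad(j=0,1).
\]
By \ref{pasting} and two-out-of-three, they are Segal equivalences, and hence
so is the inclusion of the last union in $NP^*$. So $e$ extends. For $k=1$ the
argument is the same, with $P^0$ alone.
\end{para}

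\begin{para}{The top cells.}\label{top}
Let $C$ be a strict $3$-category, and let $e:NC\to Z$ be a map to a Reedy
fibrant $4$-fold Segal space with homotopy discrete spaces of $4$-cells.
Completeness is not needed here. For $p=(p_1,p_2,p_3)$, let
$\partial[p]\subset\Delta[p]$ consist of the multisimplices that are constant
in at least one variable. Let $Z'_{p,q}$ be the space of the following data:
\begin{itemize}
\item elements $c_0,\dots,c_q\in NC_p$ that agree on $\partial[p]$;
\item a map $\Delta[p]\boxtimes\Delta[q]\to Z$ that restricts to $e(c_l)$ at
the vertex $l$, and is constant in the last variable on
$\partial[p]\boxtimes\Delta[q]$.
\end{itemize}
By the Segal conditions, the part of $Z'_{p,q}$ with given $c_l$ is equivalent
to a product of $p_1p_2p_3q$ spaces of $4$-cells of $Z$, one for each entry of
the grid. So $Z'$ is levelwise homotopy discrete. Moreover $\pi_0Z'$ satisfies
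the strict Segal conditions, and it is constant in all variables that follow a
zero. It is therefore the nerve of a strict $4$-category $C'$ with the same
cells as $C$ up to dimension $3$. The maps
\[
NC'\xleftarrow{\ \simeq\ }Z'\longrightarrow Z
\]
give a comparison that extends $e$ and is bijective on the $4$-cells between
any two parallel $3$-cells. The construction of $C'$ is strictly functorial in
$(C,Z,e)$.
\end{para}

\begin{proof}[Proof of Theorem \ref{positive}]
Let $K\subset(P^*)'$ consist of all objects, the solid $1$-cells and
$2$-cells, and all $3$-cells and $4$-cells lying between solid $2$-cells. It
is a $4$-semicategory, and its double homs $K(f,g)$ are strict $2$-categories.
By \ref{generators}(a) and \ref{top}, it is a model of $Z$.

Apply the same construction to the three maps
\[
NP^{0*}\to NP^*_{\le0},\qquad NP^{1*}\to NP^*_{\le1},\qquad
NP^{01*}\to NP^{0*}_{\le1}
\]
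given by $r_0$, $r_1$ and $r_1$. We obtain $4$-semicategories $K^0$, $K^1$ and
$K^{01}$, each with exactly one $4$-cell between any two parallel $3$-cells.
By \eqref{unitcond} and functoriality, there is a commutative square
\[
\begin{array}{ccc}
K^{01}&\longrightarrow&K^1\\
\downarrow&&\downarrow\\
K^0&\longrightarrow&K.
\end{array}
\]

Give $K(x,y)$ the unit objects $U(f)=K^1(f,f)$, and give $K^0(x,x)$ the unit
objects $K^{01}(f,f)$. Put $U(x)=K^0(x,x)$. Horizontal composition preserves
all this structure strictly, and so does $U(x)\to K(x,x)$. It remains to check
that the required functors are equivalences.

By \ref{generators}(b), each of $K^0(x,x)$, $K^1(f,f)$ and $K^{01}(f,f)$ is
non-empty, and in each of them any two parallel cells are joined by a cell,
uniquely in the top dimension. So they and all their homs are equivalent to
$*$. In particular $U(x)$ is a fair $3$-category equivalent to $*$.

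By \eqref{unitcond}, the comparison sends $U(f)$ and $U(x)$ to identities.
Composition with them therefore corresponds in $Z$ to composition with an
identity, which is an equivalence. Now if weak units go to identities, the
category $\tau$ of a model is a full subcategory of the homotopy category of
its target, and meets every isomorphism class. The same holds for all its
homs. So a functor between such models is an equivalence whenever the
corresponding functor between their targets is one. Applying this first to
$U(f)$ shows that each $K(x,y)$ is a fair $3$-category. Applying it then to
$U(x)$ shows that $K$ is a fair $4$-category.
\end{proof}

In this model only objects and $1$-cells have weak units. The identities of
$2$-cells and $3$-cells are strict.

\begin{proof}[Proof of Theorem A]
For $n\le4$, statements (i) and (ii) are Theorem~\ref{positive}. If $Z$ is a
homotopy $n$-type, the categories $\tau$ of its fair model $K$ and of the
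iterated homs of $K$ are full subcategories of fundamental groupoids. So $K$
is a fair $n$-groupoid, and $BK\simeq Z$ by \ref{basic}. This proves (iii).
For $n\ge5$, the connected $n$-type of Corollary~\ref{negative} contradicts
all three statements.
\end{proof}

\end{document}
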